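\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\let\leq=\leqslant
\let\geq=\geqslant

\title{{\bf Minimal Graphs over a Half-space:\\ non-existence and existence results}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We decide whether the Dirichlet problem for the minimal surface equation
over a half-space of $\R^n$ is solvable for all continuous boundary data. It is if
$n=3$, and it is not if $n\geq4$: for instance, $|x'|^2$ has no minimal extension,
whatever behavior is allowed at infinity. In every dimension $n\geq 4$ we find the
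exact growth of the data at which solvability is lost. We also solve the problem for
arbitrary continuous data over every mean convex domain of $\R^3$. Thus the existence
theorem of Jenkins and Serrin extends to unbounded domains in dimension three, and in
no higher dimension. Our barriers are horizontal catenoids and horizontal graphs built
from Newtonian potentials.
\end{abstract}

\section{Introduction}

This paper deals with the Dirichlet problem for the minimal surface equation over
unbounded domains of $\R^n$. The boundary data are continuous, and nothing is required
of the solution at infinity.

Over a bounded $C^2$ domain, the problem is solvable for all data if and only if the
domain is mean convex (Jenkins and Serrin \cite{JS}). Massari and Miranda \cite{MM}
solved it for all data over any convex domain {\em other than a half-space}. Planar
domains were studied by Rosenberg and Sa Earp \cite{RS}, and by Collin and Krust
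\cite{CK}, who also treat the half-plane. For a half-space of higher dimension, Edelen
and Wang \cite{EW} proved that solutions with affine data are affine, and Jiang, Wang
and Zhu \cite{JWZ} studied bounded perturbations of affine data. As far as we know, it
has remained open whether every continuous function on the boundary of a half-space of
$\R^n$, $n\geq3$, has a minimal extension.

\vskip1.5mm

We first show that the answer is negative for $n\geq4$. Let $\psi$ be a positive,
continuous function on $[0,\infty)$ which increases strictly to infinity, and set
\begin{equation}\label{test}
 I(\psi)=\int_1^\infty\Big(\frac{s}{\psi(s)}\Big)^{n-3}\,\frac{ds}{s}.
\end{equation}
If $I(\psi)<\infty$, no boundary function $\varphi(x')\geq\psi(|x'|)$ has a minimal
extension (Theorem \ref{non-existence}). Hence convexity of the domain is not
sufficient for solvability, even for polynomial data.

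\vskip1.5mm

Secondly, we show that this condition is sharp. If $I(\psi)=\infty$, any continuous
$\varphi$ with $|\varphi(x')|\leq\psi(|x'|)$ has infinitely many minimal extensions
(Theorem \ref{existence}). For $n=3$ the integral always diverges, so all continuous
data are admissible. For $n\geq4$, growth of order $|x'|(\log|x'|)^\gamma$ guarantees
solvability exactly when $\gamma\leq1/(n-3)$. This completes the solution of the problem
for convex domains (Corollary \ref{convex}).

\vskip1.5mm

Thirdly, we solve the problem for arbitrary continuous data over any mean convex $C^2$
domain of $\R^3$ (Theorem \ref{mean-convex}). By our first result, the corresponding
statement is false in $\R^n$ for all $n\geq4$.

\vskip1.5mm

Our starting point is an idea of Nelli, Sa Earp and Toubiana \cite{NST}, who used it in
the Heisenberg space for both non-existence and existence. They slide a catenoid with
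horizontal axis against a graph. This gives a height estimate which ignores the boundary
data outside the projection of the catenoid. Over a half-space one end of the catenoid
has no boundary to rest on. We therefore add a second family of barriers, in which the
fundamental solution that models a catenoidal end is replaced by a Newtonian potential
on the vertical wall above the boundary. The question then becomes whether the regions
of the wall below and above the data are thin at infinity. The integral \eqref{test}
comes from the classical thinness test for a thorn \cite{IM,PS}. We also use Miranda's
method of taking limits of subgraphs as minimizing sets \cite{Mi,Gi}. The change of
behavior at $n=4$ is akin to the failure of the half-space theorem of Hoffman and Meeks
\cite{HM} in higher dimensions.

\vskip1.5mm

We leave the following questions open.
\begin{itemize}
\item Our criterion is sharp among growth conditions. Can one characterize the
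individual functions $\varphi$ that have a minimal extension over a half-space?
\item Which mean convex domains of $\R^n$, $n\geq4$, admit a solution for all continuous
data? In low dimensions, is containing a half-space the only obstruction?
\end{itemize}

\section{The minimal surface equation over a half-space}

\subsection{The Setting}

Throughout, $n\geq3$. The graph of a $C^2$ function $u$ is minimal if and only if
\begin{equation}\label{minimal}
 \D(u):=(1+|Du|^2)\,\Delta u-D^2u(Du,Du)=0.
\end{equation}

\begin{definition}
Let $\Omega\subset\R^n$ be a domain and $\varphi\in C^0(\partial\Omega)$. A {\em minimal
extension} of $\varphi$ is a solution $u\in C^2(\Omega)\cap C^0(\overline\Omega)$ of
\eqref{minimal} with $u=\varphi$ on $\partial\Omega$.
\end{definition}

We write $x=(x',h)\in\R^{n-1}\times\R$ and $H=\{x\in\R^n:h>0\}$. The vertical coordinate
of $\R^{n+1}$ is $z$. The {\em wall} $\partial H\times\R$ is a copy of $\R^n$ with
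coordinates $y=(x',z)$, and $e$ is its upward unit vector. A point of $\R^{n+1}$ will be
written either as $(x,z)$ or as $(y,h)$. Open balls of $\R^n$ are denoted by $B_R(y)$,
or by $B_R$ if they are centered at the origin.

\medskip

\noindent{\bf Maximum Principle.} {\em Two minimal hypersurfaces which touch at an
interior point, one lying on one side of the other, coincide near that point. If
$\D(b_1)\geq0\geq\D(b_2)$ and $b_1\leq b_2$, with equality at an interior point, then
$b_1=b_2$ near that point.}

\begin{definition}
A {\em growth function} is a continuous, strictly increasing, unbounded function
$\psi:[0,\infty)\to(0,\infty)$. We set $r(t)=\psi^{-1}(t)$ for $t\geq\psi(0)$, and
$r(t)=0$ for $0\leq t<\psi(0)$. The {\em thorn} of $\psi$ is
\[
 T=\{(x',z): z\leq-\psi(|x'|)\}.
\]
\end{definition}

For $n\geq4$, Fubini's theorem gives
$I(\psi)=\int_{\psi(1)}^\infty(r(t)^{n-3}-1)\,t^{2-n}dt$. As $r$ is non decreasing,
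\begin{equation}\label{equiv}
 I(\psi)<\infty\iff\int_1^\infty r(t)^{n-3}t^{2-n}dt<\infty
 \iff\sum_{i\geq1}\Big(\frac{r(2^i)}{2^i}\Big)^{n-3}<\infty .
\end{equation}
In particular, $I(\psi)<\infty$ implies that $r(t)/t\to0$ as $t\to\infty$.

\subsection{Minimizing Sets}

A set $E\subset\R^{n+1}$ is {\em minimizing} in an open set $U$ if no modification of $E$
in a compact subset of $U$ decreases its perimeter. We use three classical facts
\cite{Gi}.

\begin{itemize}
\item[(M1)] Suppose that $E_j$ is minimizing in $U_j$, and that each compact subset of an
open set $U$ lies in $U_j$ for $j$ large. Then a subsequence converges in
$L^1_{loc}(U)$ to a set $F$ which is minimizing in $U$. By the density estimates, the
boundaries converge locally in the Hausdorff sense. In particular, a compact subset of
$U$ lying in the interior of $F$ lies in $E_j$ for $j$ large.
\item[(M2)] If moreover $F$ is a half-space, then on compact subsets of $U$ the boundaries
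$\partial E_j$ are eventually graphs over $\partial F$, and they converge smoothly.
\item[(M3)] A nonempty set which is minimizing in $\R^{n+1}$ and is contained in a
half-space is itself a half-space. This holds in every dimension; see
\cite[Chapter 17]{Gi} or \cite{BG}.
\end{itemize}

\begin{lemma}\label{minimizing}
Let $0<R\leq\infty$ and let $u$ solve \eqref{minimal} in $H\cap B_R$. Assume that $u$ is
continuous up to $\partial H\cap B_R$, with boundary value $\varphi$. Then the subgraph
$E=\{(x,z):x\in H\cap B_R,\ z<u(x)\}$ is minimizing in
\[
 U=(B_R\times\R)\setminus\{(y,0):z\leq\varphi(x')\}.
\]
\end{lemma}

\begin{proof}
Let $F$ agree with $E$ outside a compact subset of an open set $V\Subset U$. By the
continuity of $u$, there is $\eta>0$ such that $E\cap V\subset\{h>2\eta\}$. Removing
$V\cap\{h\leq\eta\}$ from $F$ does not increase the perimeter of $F$ in $V$, since we cut
along a hyperplane. The new set differs from $E$ in a compact subset of
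$(H\cap B_R)\times\R$. There $E$ is minimizing, because it is calibrated by the divergence
free unit field $(-Du,1)/\sqrt{1+|Du|^2}$.
\end{proof}

\subsection{Horizontal Catenoids}

A catenoid of $\R^{n+1}$ whose axis is the $h$ axis has an equation $|y|=\varrho(h)$.
Rescaling a fixed compact piece of it, we get a constant $\lambda=\lambda(n)$ with the
following property. For each $c>0$ there is a compact minimal hypersurface
\[
 \mathcal C=\{(y,h):|y|=\varrho(h),\ 0\leq h\leq c\},\qquad 0<\varrho<\lambda c .
\]
The next estimate is the catenoid argument of \cite{NST} in our setting.

\begin{lemma}\label{catenoid}
Let $Q=\{(x',h):|x'-x_0'|\leq\lambda c,\ 0\leq h\leq c\}$. Let $u\in C^0(Q)$ solve
\eqref{minimal} in the interior of $Q$. If $u\geq M$ on $Q\cap\{h=0\}$ and on
$Q\cap\{h=c\}$, then
\[
 u(x_0',h)\geq M-\lambda c\qquad\text{for }0\leq h\leq c.
\]
\end{lemma}

\begin{proof}
Let $\mathcal C_s$ be the translate of $\mathcal C$ with axis $\{y=(x_0',s)\}$. For $s$
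very negative, $\mathcal C_s$ is below the graph of $u$. Increase $s$ up to the first
value $s_0$ at which they meet. By the maximum principle, the contact set contains a
point of $\partial\mathcal C_{s_0}$. The height of this point is at least $M$, so
$s_0\geq M-\lambda c$. Since $\mathcal C_{s_0}$ has no point above the graph,
$u(x_0',h)\geq s_0+\varrho(h)>s_0$.
\end{proof}

\subsection{Barriers Built from Harmonic Functions}

These barriers are horizontal graphs $h=b(y)$. We fix $\kappa=\kappa(n)$ such that any
non negative harmonic function $v$ in a ball $B_\rho(y)$ satisfies
\begin{equation}\label{hessian}
 |D^2v(y)|\leq\kappa\,v(y)/\rho^2 .
\end{equation}

\begin{lemma}\label{barrier}
Let $f$ be harmonic in an open set of $\R^n$, with $0\leq f\leq1$ and
$|D^2f|\leq\kappa/\rho^2$.
\begin{enumerate}
\item[{\rm (A)}] If $\varepsilon=\sqrt{2/(27\kappa)}$, then
$b=\varepsilon\rho\,(f+f^2)$ satisfies $\D(b)\geq0$.
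\item[{\rm (B)}] If $c>0$ and $\rho\geq4c\sqrt\kappa$, then $b=2c\,(2f-f^2)$ satisfies
$\D(b)\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Delta f=0$, any $C^2$ function $G$ satisfies
\[
 \D(G(f))=G''(f)\,|Df|^2-G'(f)^3\,D^2f(Df,Df).
\]
In case (A), $G''=2\varepsilon\rho$ and $|G'|\leq3\varepsilon\rho$. In case (B),
$G''=-4c$ and $|G'|\leq4c$. In both cases $|G'|^3\kappa/\rho^2\leq|G''|$.
\end{proof}

\section{Non existence Results}

\begin{theo}\label{non-existence}
Let $n\geq4$ and let $\psi$ be a growth function with $I(\psi)<\infty$. Let $\varphi$ be a
continuous function on $\partial H$ such that $\varphi(x')-\psi(|x'|)$ is bounded below,
or $\varphi(x')+\psi(|x'|)$ is bounded above. Then $\varphi$ has no minimal extension
over $H$.
\end{theo}

\begin{proof}
Changing the sign and adding a constant, we may assume that
$\varphi(x')\leq-\psi(|x'|)$. Suppose that $u$ is a minimal extension. Let $\Sigma$ be its
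graph over $H$ and let $E$ be its subgraph. Then
\begin{equation}\label{closure}
 \overline E\subset\{h\geq0\},\qquad \overline E\cap\{h=0\}\subset T\times\{0\},
 \qquad\partial E\cap\{h>0\}=\Sigma .
\end{equation}
Let $\ell=\{-te:t\geq0\}$, a ray in the wall.

\medskip

\noindent{\bf Claim 1.} {\em There are $R_j\to\infty$ such that $R_j^{-1}E$ converges to
$\{h>0\}$ in $L^1_{loc}(\R^{n+1})$.}

\smallskip

Since $r(t)/t\to0$, any compact subset of $\R^{n+1}\setminus\ell$ misses
$R^{-1}T\times\{0\}$ for $R$ large. We apply Lemma \ref{minimizing} and (M1). Along a
subsequence of any sequence $R\to\infty$, the sets $R^{-1}E$ converge to a set
$F\subset\{h\geq0\}$ which is minimizing in $\R^{n+1}\setminus\ell$. We call $F$ a limit
set.

In a fixed ball, the boundary of the tube of radius $\sigma$ around $\ell$ has area
$O(\sigma^{n-1})$. So any competitor can be made to agree with $F$ in this tube, at a cost
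$O(\sigma^{n-1})$ in its perimeter outside the open tube. Letting $\sigma\to0$, we see
that $F$ has locally finite perimeter and is minimizing in $\R^{n+1}$. By (M3), $F$ is
empty or $F=\{h>c\}$ with $c\geq0$.

The family of limit sets is invariant under dilations and closed in $L^1_{loc}$. If it
contains some $\{h>c\}$, it therefore contains $\{h>0\}$, as claimed.

Otherwise all limit sets are empty. By the Hausdorff convergence in (M1), we then have
$\dist(X,\ell)/|X|\to0$ as $X\in\Sigma$ goes to infinity. This means that
$u(x)/|x|\to-\infty$ as $|x|\to\infty$. Let $\beta>0$. As $\varphi\leq0$, we have
$u\leq-\beta h$ on the boundary of every large half-ball, hence in $H$. Since $\beta$ is
arbitrary, this is absurd. Claim 1 is proved.

\medskip

\noindent{\bf Claim 2.} {\em Fix $\delta\in(0,1/2)$, and let
$S_j=\{y:|y|=R_j,\ \dist(y,\ell)\geq\delta R_j\}$. For any $M>0$ and for $j$ large,
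$\overline E$ does not meet $S_j\times[0,M]$.}

\smallskip

Consider the connected open set
$O=\{y:\frac12<|y|<2,\ \dist(y,\ell)>\delta/2\}$. By Claim 1 and (M2), for $j$ large,
\[
 R_j^{-1}E\cap\big(O\times(-1,1)\big)=\{(y,h):y\in O,\ g_j(y)<h<1\},
\]
where $g_j\to0$ smoothly. The graph of $g_j$ is a part of $R_j^{-1}\Sigma$. So $g_j$ is
positive and solves \eqref{minimal}, which is uniformly elliptic since $Dg_j$ is bounded.
By Harnack's inequality, $g_j\geq g_j(e)/C$ on $R_j^{-1}S_j$, with $C$ independent of
$j$.

Set $c_j=R_jg_j(e)$. The point $(y,h)=(R_je,c_j)$ lies on $\Sigma$, that is,
$u(0,c_j)=R_j$. As $u$ is bounded on compact subsets of $\overline H$, we get
$c_j\to\infty$. Since $\overline E$ misses $S_j\times[0,c_j/C)$ for $j$ large, Claim 2
follows.

\medskip

\noindent{\bf Claim 3.} {\em Let $\varepsilon$ be as in Lemma \ref{barrier}. There are
$L\geq2$ and $m_0>0$ such that, for all $m\geq m_0$, the set $E$ does not meet
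$B_m(Lme)\times(0,\varepsilon m/2)$.}

\smallskip

Given $m>0$, $\delta\in(0,1/2)$ and $j$, we set $\rho(t)=m+r(t)$ for $0\leq t<R_j/2$, and
$\rho(t)=m+r(t)+\delta R_j$ for $t\geq R_j/2$. Define
\[
 v(y)=2^{n-2}\int_0^\infty\frac{\rho(t)^{n-3}}{|y+te|^{n-2}}\,dt .
\]
By \eqref{equiv}, $v$ is finite and harmonic outside $\ell$.

Suppose that $|y+t_0e|\leq\rho(t_0)$ for some $t_0\geq0$. For
$t_0\leq t\leq t_0+\rho(t_0)$ we have $|y+te|\leq2\rho(t_0)$ and $\rho(t)\geq\rho(t_0)$.
Hence $v(y)\geq1$. It follows that $v\geq1$ on each of the three sets
\begin{equation}\label{three}
 T,\qquad\{y:\dist(y,\ell)\leq m\},\qquad\partial B_{R_j}\setminus S_j .
\end{equation}

On the other hand, if $L\geq2$ and $y\in B_m(Lme)$, then $|y+te|\geq(L-1)m+t$. We
estimate the three terms of $\rho$ separately and obtain
\[
 v(y)\leq C(n)\Big((L-1)^{3-n}+\int_0^\infty\frac{r(t)^{n-3}}{(m+t)^{n-2}}\,dt
 +\delta^{n-3}\Big).
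\]
The integral tends to $0$ as $m\to\infty$, by \eqref{equiv} and dominated convergence. As
$n\geq4$, we can fix $L$, $\delta$ and $m_0$ so that
\begin{equation}\label{small}
 v\leq1/2\quad\text{on }B_m(Lme),\qquad\text{for all $m\geq m_0$ and all $j$.}
\end{equation}

Now fix $m\geq m_0$. Take $j$ so large that $R_j>(L+1)m$ and that Claim 2 holds with
$M=2\varepsilon m$. Set
\[
 f=1-\min(v,1),\qquad b=\varepsilon m\,(f+f^2).
\]
The function $b$ is continuous and $0\leq b\leq2\varepsilon m$. Where $b>0$, the distance
to $\ell$ exceeds $m$, so $|D^2f|\leq\kappa/m^2$ by \eqref{hessian}. Lemma
\ref{barrier}(A) gives $\D(b)\geq0$ there.

We show that $h\geq b(y)$ on $\overline E\cap\{|y|\leq R_j\}$. If not, $b(y)-h$ attains a
positive maximum $s$ on this set. Let $(y_1,h_1)$ be any maximum point. Then $b(y_1)>0$,
so $y_1$ lies in none of the sets \eqref{three}. By \eqref{closure}, $h_1>0$. By Claim 2,
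$y_1\notin S_j$, and so $|y_1|<R_j$. The point is not interior to $E$, since we could then
decrease $h$. Therefore it lies on $\Sigma$.

At this point $\Sigma$ touches the graph of $b-s$ from one side. Hence $\Sigma$ is locally
a horizontal graph $h=g(y)$, with $\D(g)=0$, $g\geq b-s$ and equality at $y_1$. By the
maximum principle, $g=b-s$ near $y_1$. Thus the set of all such $y_1$ is open in $\R^n$.
It is also compact and nonempty, which is impossible.

By \eqref{small}, $b\geq3\varepsilon m/4$ on $B_m(Lme)$. Claim 3 follows.

\medskip

Finally, we apply Claim 3 with $m=R_i$. For all large $i$, the set $R_i^{-1}E$ misses the
fixed open subset $B_1(Le)\times(0,\varepsilon/2)$ of $\{h>0\}$. This contradicts Claim 1.
\end{proof}

\begin{remark}
{\rm For $n\geq4$, the theorem applies to $\varphi=|x'|^{\alpha}$ with any $\alpha>1$, and
to $\varphi=|x'|\,(\log(2+|x'|))^\gamma$ with any $\gamma>1/(n-3)$.}
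\end{remark}

\section{Existence Results}

\subsection{Compactness Theorem}

A $C^2$ domain is {\em mean convex} if its boundary has non negative mean curvature with
respect to the inner normal. We will use the following standard statement.

\medskip

\noindent{\bf Compactness Theorem.} {\em Let $\Omega$ be a mean convex $C^2$ domain and
$\varphi\in C^0(\partial\Omega)$. Let $u_k$ solve \eqref{minimal} in $\Omega\cap B_k$, and
take continuously the value $\varphi$ on $\partial\Omega\cap B_k$. Assume that
\[
 \limsup_{k\to\infty}\ \sup_{\Omega\cap B_R}|u_k|<\infty\qquad\text{for every }R.
\]
Then a subsequence converges in $C^2_{loc}(\Omega)$ to a minimal extension of $\varphi$.}

\medskip

Interior convergence follows from the interior gradient estimate and Schauder theory
\cite[Chapter 16]{GT}. The limit takes the boundary value because the barriers at a mean
convex boundary \cite[Sections 14.3 and 14.5]{GT} are local. They depend on the solution
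only through a local height bound.

\subsection{Construction of Barriers}

The {\em equilibrium potential} of a compact set $A\subset\R^n$ is harmonic outside $A$,
takes values in $[0,1]$ and tends to $0$ at infinity. We recall Wiener's test at infinity
\cite[Chapter 3]{PS}. {\em If $A\subset\R^n$ is closed and
\[
 \sum_i2^{-i(n-2)}\capa\big(A\cap\{2^i\leq|y|\leq2^{i+1}\}\big)=\infty,
\]
then the equilibrium potentials of $A\cap\overline{B_R}$ converge pointwise to $1$ as
$R\to\infty$.} Here $\capa$ is the Newtonian capacity.

\begin{lemma}\label{wiener}
Assume that $I(\psi)=\infty$. Let $\rho\geq1$, $\eta>0$ and $y_0\in\R^n$. There is a
compact set $A\subset\R^n\setminus\{y_0\}$ with the following properties.
\begin{enumerate}
\item The closed $3\rho$-neighborhood of $A$ lies in $\{z<-\psi(|x'|)\}$.
\item The equilibrium potential $v$ of $A$ satisfies $v(y_0)>1-\eta$.
\end{enumerate}
\end{lemma}

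\begin{proof}
Let $r_i=\min(r(2^i),2^i)$, which tends to infinity. Consider the solid cylinders
\[
 Z_i=\{(x',z):|x'|\leq r_i/2,\ \ 2\cdot2^i\leq-z\leq3\cdot2^i\}
 \subset\{2^{i+1}\leq|y|<2^{i+2}\}.
\]
Choose $i_0\geq1$ such that $r_i\geq6\rho$ and $y_0\notin Z_i$ for $i\geq i_0$. For such
$i$, a point of the closed $3\rho$-neighborhood of $Z_i$ satisfies $|x'|\leq r_i$ and
$-z>2^i\geq\psi(r_i)$. This gives the first property for any finite union of these
cylinders.

The uniform probability measure on $Z_i$ has potential at most $C\,2^{-i}r_i^{3-n}$ if
$n\geq4$, and at most $C\,i\,2^{-i}$ if $n=3$. Hence
\[
 2^{-i(n-2)}\capa(Z_i)\geq
 \begin{cases}
  C^{-1}(r_i/2^i)^{n-3}&\text{if }n\geq4,\\
  C^{-1}/i&\text{if }n=3.
 \end{cases}
\]
The sum over $i\geq i_0$ diverges, by \eqref{equiv} when $n\geq4$. By Wiener's test we may
take $A=Z_{i_0}\cup\dots\cup Z_J$ with $J$ large.
\end{proof}

\subsection{Existence on a Half-space}

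\begin{theo}\label{existence}
Let $n\geq3$ and let $\psi$ be a growth function with $I(\psi)=\infty$. Let $\varphi$ be a
continuous function on $\partial H$ with $|\varphi(x')|\leq\psi(|x'|)$. Then, for each
$a\in\R$, there is a minimal extension $u$ of $\varphi$ over $H$ with $u(0,1)=a$.
\end{theo}

\begin{proof}
For $k\geq2$, let $\Omega_k$ be a smooth bounded convex domain with
$H\cap B_k\subset\Omega_k\subset H$. For $\theta\in\R$, the function
$\varphi(x')+\theta h$ on $\partial\Omega_k$ has a minimal extension $u_k^\theta$
\cite[Theorem 16.8]{GT}. By comparison, $u_k^\theta$ depends continuously on $\theta$, and
$u_k^\theta-\theta h$ is bounded independently of $\theta$. So we can choose $\theta$ such
that $u_k:=u_k^\theta$ satisfies
\begin{equation}\label{normal}
 u_k(0,1)=a .
\end{equation}

We first prove that $(u_k)$ is bounded on each compact set $K\subset H$. Suppose that,
along a subsequence, $t_k=u_k(x_k)\to+\infty$ with $x_k\in K$. The case $t_k\to-\infty$
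reduces to this one by a change of sign.

\medskip

\noindent{\bf Claim 1.} {\em There is $c>1$ such that, along a subsequence,
$u_k\to+\infty$ uniformly on compact subsets of $\{h=c\}$.}

\smallskip

We may assume that $x_k\to x_\infty\in K$. Let $E_k$ be the subgraph of $u_k-t_k$. Its
boundary value $\varphi-t_k$ tends to $-\infty$ locally uniformly. By Lemma
\ref{minimizing}, $E_k$ is minimizing in any given ball for $k$ large. By (M1), a
subsequence converges to a set $F\subset\{h\geq0\}$ which is minimizing in $\R^{n+1}$,
with $(x_\infty,0)\in\partial F$. By (M3), $F=\{h>c_0\}$ for some $c_0$. By (M1) again, on
any compact subset of $\{h>c_0\}\subset\R^n$ we have $u_k>t_k$ for $k$ large. Any
$c>\max(c_0,1)$ has the required property.

\medskip

Fix $\rho\geq\max(\lambda c,\,4c\sqrt\kappa,\,1)$. Let $A$ and $v$ be given by Lemma
\ref{wiener} with $y_0=(0,a)$ and $\eta=1/(4c)$. Outside $A$, we set
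\[
 f=1-v,\qquad b=2c\,(2f-f^2).
\]
Then $b\geq0$, $b(y_0)<1$, and $b\to2c$ at infinity. By \eqref{hessian} and Lemma
\ref{barrier}(B), $\D(b)\leq0$ where $\dist(y,A)>\rho$. Choose $R>|a|$ such that
$A\subset B_R$ and $b>c$ on $\partial B_R$. For $k$ large, consider the compact set
\[
 \Gamma_k=\{(y,h):|y|\leq R,\ \ 0\leq h\leq c,\ \ z\geq u_k(x',h)\}.
\]

\noindent{\bf Claim 2.} {\em For $k$ large in the subsequence, every
$(y,h)\in\Gamma_k$ satisfies $h<c$ and $\dist(y,A)>\rho$.}

\smallskip

By Claim 1, for $k$ large we have $u_k(\xi,c)>R+\lambda c$ whenever
$|\xi|\leq R+\lambda c$. This gives $h<c$ on $\Gamma_k$.

Now let $y=(x',z)$ satisfy $|y|\leq R$ and $\dist(y,A)\leq\rho$. If
$|\xi-x'|\leq\lambda c$, the point $(\xi,z+\lambda c)$ is within distance $3\rho$ of $A$.
Therefore
\[
 u_k(\xi,0)=\varphi(\xi)\geq-\psi(|\xi|)>z+\lambda c .
\]
We also have $u_k(\xi,c)>z+\lambda c$. Lemma \ref{catenoid} yields $u_k(x',h)>z$ for all
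$h\in[0,c]$. So $\Gamma_k$ has no point over $y$, and Claim 2 is proved.

\medskip

Fix such a $k$. By \eqref{normal}, $(y_0,1)\in\Gamma_k$. Hence $h-b(y)$ has a positive
maximum $s$ on $\Gamma_k$. Let $(y_1,h_1)$ be any maximum point. We have $h_1>0$ because
$b\geq0$. We have $|y_1|<R$ because $b>c$ on $\partial B_R$. By Claim 2, $h_1<c$ and
$\D(b)\leq0$ near $y_1$. The point lies on the graph of $u_k$, since otherwise we could
increase $h$.

Near this point, the graph of $u_k$ is thus a horizontal graph $h=g(y)$, with $\D(g)=0$,
$g\leq b+s$ and equality at $y_1$. By the maximum principle, $g=b+s$ near $y_1$. So the
set of all such $y_1$ is open, compact and nonempty in $\R^n$. This contradiction proves
that $(u_k)$ is bounded on compact subsets of $H$.

In particular, $(u_k)$ is locally bounded on $\{h=1\}$, and it equals $\varphi$ on
$\{h=0\}$. Lemma \ref{catenoid}, applied to $\pm u_k$ with $c=1$, bounds it on compact
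subsets of $\{0\leq h\leq1\}$. The Compactness Theorem gives a minimal extension $u$, and
$u(0,1)=a$ by \eqref{normal}.
\end{proof}

Every continuous function on $\partial H$ is dominated in absolute value by some
$\psi(|x'|)$, and $I(\psi)=\infty$ when $n=3$. Combining Theorems \ref{non-existence} and
\ref{existence} with the theorem of Massari and Miranda \cite{MM}, we obtain the
following.

\begin{coro}\label{convex}
Let $n\geq3$ and let $\Omega\subsetneq\R^n$ be a convex domain. Every continuous function
on $\partial\Omega$ has a minimal extension, unless $\Omega$ is a half-space and
$n\geq4$. In that case, given a growth function $\psi$, all continuous data with
$|\varphi(x')|\leq\psi(|x'|)$ have a minimal extension if and only if $I(\psi)=\infty$.
\end{coro}

\subsection{Existence on Mean Convex Domains of $\R^3$}

The next lemma is a known variant of the half-space theorem \cite{HM}. We recall the
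argument.

\begin{lemma}\label{planes}
Let $\Omega\subsetneq\R^3$ be a mean convex $C^2$ domain whose closure contains a plane.
Then $\Omega$ is a half-space or a slab.
\end{lemma}

\begin{proof}
Let the plane be $\{h=0\}$. Each component of $\R^3\setminus\Omega$ has connected
interior, so it lies on one side of this plane. Let $K$ be the union of the components
lying in $\{h\leq0\}$. Suppose that $K\neq\emptyset$, and translate so that
$\sup_Kh=0$.

Assume that $K$ misses $\{h=0\}$. Then $K$ misses a closed ball $\overline{B_{2\sigma}}$.
For $0<t\leq\sigma$, consider the half-catenoids
\[
 h=-\delta+t\operatorname{arccosh}(|x'|/t),\qquad|x'|\geq t .
\]
For $\delta>0$ small, their boundaries lie in the ball, and the one with $t=\sigma$ misses
$K$. As $t\to0$ they converge to the plane $\{h=-\delta\}$ away from the axis, and $K$ has
points above this plane. Their parts in $\{h\leq0\}$ are compact. So, as $t$ decreases,
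there is a first contact with $K$, at an interior point of a half-catenoid. By mean
convexity and the maximum principle, this half-catenoid lies in $\partial K$. This is
absurd, since $h$ is unbounded above on it.

Hence $K$ touches $\{h=0\}$. By the maximum principle, this plane lies in
$\partial\Omega$. As $\Omega$ is connected, it lies above the plane. The same argument
applies to the components on the other side, and the lemma follows.
\end{proof}

\begin{theo}\label{mean-convex}
Let $\Omega\subsetneq\R^3$ be a mean convex $C^2$ domain, bounded or not. Then every
continuous function $\varphi$ on $\partial\Omega$ has a minimal extension.
\end{theo}

\begin{proof}
By Theorem \ref{existence}, we may assume that $\Omega$ is not a half-space. Extend
$\varphi$ continuously to $\R^3$. Choose $R_k\geq k$ such that $\partial B_{R_k}$ is
transverse to $\partial\Omega$. Let $u_k$ be a variational solution with data $\varphi$ in
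the bounded Lipschitz open set $\Omega\cap B_{R_k}$. It solves \eqref{minimal}, and it
takes continuously the value $\varphi$ on the mean convex part
$\partial\Omega\cap B_{R_k}$ of the boundary \cite[Chapters 14 and 15]{Gi}. By the
Compactness Theorem, it is enough to bound $(u_k)$ on bounded subsets of $\Omega$.

\medskip

\noindent{\bf Case 1.} {\em $\Omega$ is a slab.} The bound is given by Lemma
\ref{catenoid}, applied to $\pm u_k$.

\medskip

\noindent{\bf Case 2.} {\em $\Omega$ is not a slab.} Suppose that, up to a change of sign
and a subsequence, $u_k(x_k)\to+\infty$ with $(x_k)$ bounded. Let $\Sigma_k$ be the graph
of $u_k$ and $X_k=(x_k,u_k(x_k))$. We can choose $s_k\to\infty$ so that the closed ball
$\mathcal B_k\subset\R^4$ with center $X_k$ and radius $s_k$ lies in $B_{R_k}\times\R$ and
misses $\{(x,z):x\in\partial\Omega,\ z\leq\varphi(x)\}$.

Then $\Sigma_k$ is properly embedded in $\mathcal B_k$, and it is stable because it is a
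graph. The part of the subgraph lying in $\mathcal B_k$ has compact closure in
$(\Omega\cap B_{R_k})\times\R$. On this set we apply the divergence theorem to
$(-Du_k,1)/\sqrt{1+|Du_k|^2}$, and get
\[
 |\Sigma_k\cap\mathcal B_k|\leq|\partial\mathcal B_k|=2\pi^2s_k^3 .
\]
By the curvature estimate of Schoen, Simon and Yau \cite{SSY} for stable minimal
hypersurfaces of $\R^4$ with such a volume bound, the second fundamental form of
$\Sigma_k$ is at most $C/s_k$ in the concentric ball of radius $s_k/2$.

Translate $X_k$ vertically to height $0$. Along a subsequence, the sheet of $\Sigma_k$
through $X_k$ converges to a hyperplane contained in $\overline\Omega\times\R$. The
projection of this hyperplane to $\R^3$ contains a plane. By Lemma \ref{planes}, $\Omega$
is a half-space or a slab, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} \textsc{E. Bombieri, E. Giusti:} {\em Harnack's inequality for elliptic
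differential equations on minimal surfaces,} Invent. Math. 15 (1972), 24--46.

\bibitem{CK} \textsc{P. Collin, R. Krust:} {\em Le probl\`eme de Dirichlet pour
l'\'equation des surfaces minimales sur des domaines non born\'es,} Bull. Soc. Math.
France 119 (1991), 443--462.

\bibitem{EW} \textsc{N. Edelen, Z. Wang:} {\em A Bernstein-type theorem for minimal
hypersurfaces over convex domains,} Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 39
(2022).

\bibitem{GT} \textsc{D. Gilbarg, N. S. Trudinger:} {\em Elliptic Partial Differential
Equations of Second Order,} second edition, Springer (1983).

\bibitem{Gi} \textsc{E. Giusti:} {\em Minimal Surfaces and Functions of Bounded
Variation,} Birkh\"auser (1984).

\bibitem{HM} \textsc{D. Hoffman, W. H. Meeks III:} {\em The strong halfspace theorem for
minimal surfaces,} Invent. Math. 101 (1990), 373--377.

\bibitem{IM} \textsc{K. It\^o, H. P. McKean:} {\em Diffusion Processes and their Sample
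Paths,} Springer (1965).

\bibitem{JS} \textsc{H. Jenkins, J. Serrin:} {\em The Dirichlet problem for the minimal
surface equation in higher dimensions,} J. Reine Angew. Math. 229 (1968), 170--187.

\bibitem{JWZ} \textsc{G. Jiang, Z. Wang, J. Zhu:} {\em Stability of Edelen--Wang's
Bernstein type theorem for the minimal surface equation,} J. Funct. Anal. (2023).

\bibitem{MM} \textsc{U. Massari, M. Miranda:} {\em Minimal Surfaces of Codimension One,}
North-Holland (1984).

\bibitem{Mi} \textsc{M. Miranda:} {\em Superficie minime illimitate,} Ann. Scuola Norm.
Sup. Pisa (4) 4 (1977), 313--322.

\bibitem{NST} \textsc{B. Nelli, R. Sa Earp, E. Toubiana:} {\em Minimal graphs in $Nil_3$:
existence and non-existence results,} arXiv:1508.01724.

\bibitem{PS} \textsc{S. C. Port, C. J. Stone:} {\em Brownian Motion and Classical
Potential Theory,} Academic Press (1978).

\bibitem{RS} \textsc{H. Rosenberg, R. Sa Earp:} {\em The Dirichlet problem for the minimal
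surface equation on unbounded planar domains,} J. Math. Pures Appl. 68 (1989), 163--183.

\bibitem{SSY} \textsc{R. Schoen, L. Simon, S.-T. Yau:} {\em Curvature estimates for
minimal hypersurfaces,} Acta Math. 134 (1975), 275--288.

\end{thebibliography}
\end{document}
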